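\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\GL{{\rm GL}}
\def\PSL{{\rm PSL}}
\def\ed{{\rm ed}}

\begin{document}
\title[Cubic hypersurfaces]{The conjecture of Cassels and Swinnerton-Dyer over perfect fields of characteristic 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every cubic hypersurface of dimension at least 2 over a perfect field of characteristic 3 has a rational point. Hence the conjecture of Cassels and Swinnerton-Dyer holds over these fields in all dimensions. We also solve the Hermite--Joubert problem over infinite fields of characteristic 3, perfect or not, and prove the unirationality of cubic fibrations in this characteristic.
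\end{abstract}
\maketitle

\section{Introduction}\label{s1}
Our ground field $K$ has characteristic 3, except in the last section.
The aim of this paper is to prove the conjecture of Cassels and Swinnerton-Dyer when $K$ is perfect.
The conjecture says that a cubic hypersurface which has a point over an extension of degree prime to 3 has a point over the ground field.
It is classical for plane cubics, and over a finite field it follows from this case and the theorem of Chevalley--Warning.
Coray \cite{C} proved it over local fields. He also showed that a smooth cubic surface over a perfect field satisfying the hypothesis has a point of degree 1, 4 or 10, and Voisin \cite{V} removed the degree 10 in characteristic 0.
The results known to us in arbitrary dimension all use arithmetic properties of the ground field.
In characteristic $p$, the closest earlier work is that of Kato and Kuzumaki \cite{KK}. They relate zero-cycles of degree one on hypersurfaces of degree $p$ to the $p$-dimension of the field, which is at most one for a perfect field.
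Colliot-Th\'el\`ene and Madore \cite{CM} found cubic surfaces with no zero-cycle of degree one over fields of characteristic 0 and cohomological dimension one.

In this paper we produce rational points rather than zero-cycles, and we assume nothing on the Galois group of $K$.
If $q=[K:K^3]$ is finite, then every cubic form in at least $(q+1)^2$ variables has a nontrivial zero over $K$. In particular four variables suffice over a perfect field, and this is best possible (Theorem \ref{main}).
The conjecture for perfect $K$ follows (Corollary \ref{CSD}).
For imperfect $K$ we do not settle the conjecture below this number of variables.

To find the point in the perfect case, we look for a line on which the cubic form $F$ is killed by all derivations, so that
$$F(sx+ty)=F(x)s^3+F(y)t^3 .$$
Such a line meets the hypersurface in a purely inseparable point, unless it is contained in it.
Through any point of the projective space there is such a line defined over an extension of degree at most 2, and a quadratic extension is harmless for a cubic form.
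For imperfect fields we use linear spaces of higher dimension in place of lines.
The proofs are elementary. They follow the method of diagonalization of Brauer \cite{Br}, Lewis \cite{Lw} and Birch \cite{Bi}, together with an estimate of Leep \cite{Le}.

We give two applications.
First, in characteristic 3 a fibration in smooth cubic hypersurfaces of dimension at least 2 over a unirational variety is unirational, whatever the dimension of the base (Theorem \ref{fibration}).
The second concerns twisted forms, for which the perfectness of $K$ is not needed.
Recall that Hermite and Joubert reduced the general equations of degree $n=5$ and $n=6$ to the form
\begin{equation}\label{HJform}
T^n+a_2T^{n-2}+a_4T^{n-4}+a_5T^{n-5}+\cdots+a_n=0
\end{equation}
by Tschirnhaus transformations without auxiliary radicals.
The Hermite--Joubert problem asks for which $n$ this can be done.
In characteristic 0, Reichstein \cite{R} showed that it is impossible for $n=3^a$ and for $n=3^a+3^b$ $(a>b)$. See Brassil--Reichstein \cite{BR} for the other degrees and for the relation with the conjecture above.
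We show that in characteristic 3 it is possible for every $n\geq 5$ (Theorem \ref{HJ}).
Similarly, a smooth cubic form in at least four variables over a perfect field of characteristic 3 still has a zero after any twist by a finite group (Theorem \ref{twist}).
In Section \ref{s7} we prove an analogue of the main theorem for quartic forms in characteristic 2.

\section{Preliminaries}\label{s2}

Let $K$ be a field of characteristic 3, let $V$ be a vector space of dimension $n$ over $K$, and let $F$ be a cubic form on $V$.
By a zero of a form we always mean a nonzero vector at which it vanishes.
We say that a form vanishes on a subspace if its restriction is the zero polynomial.
For an extension $L$ of $K$ we put $V_L=V\otimes_K L$.
We set
$$P(x,y)=\sum_{i=1}^n y_i\frac{\partial F}{\partial x_i}(x).$$
This polynomial is quadratic in $x$ and linear in $y$, and we have
\begin{equation}\label{polar}
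F(x+y)=F(x)+P(x,y)+P(y,x)+F(y).
\end{equation}

We denote by $K^3$ the subfield of cubes of $K$, and by $K^{\rm perf}=\bigcup_e K^{1/3^e}$ the perfect closure of $K$.
If $L$ is a finite extension of $K$, then $[L^3:K^3]=[L:K]$. Computing $[L:K^3]$ in two ways, we get
\begin{equation}\label{degree}
[L:L^3]=[K:K^3].
\end{equation}
We call $L$ a quadratic tower over $K$ if it is obtained from $K$ by finitely many successive extensions of degree at most 2.
The next lemma is well known.

\begin{lemma}\label{chord}
If $F$ has a zero over a quadratic tower over $K$, then it has a zero over $K$.
\end{lemma}
\begin{proof}
It is enough to treat a quadratic extension $K(\theta)$. Let $a+\theta b$ be a zero of $F$, with $a,b\in V$.
If $a$ and $b$ are linearly dependent, this zero is a multiple of a vector of $V$, and we are done.
So we may assume that $a$ and $b$ are independent, and also that $F(b)\neq0$.
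Then $F(a+Tb)\in K[T]$ has degree 3 and is divisible by the minimal polynomial of $\theta$.
The quotient has a root $c\in K$, and $a+cb$ is a zero of $F$.
\end{proof}

The following is Leep's estimate \cite{Le} in the form we need. We recall the argument.

\begin{lemma}\label{quadrics}
Put $N_m=m(m+1)/2+1$. Any $m$ quadratic forms $Q_1,\ldots,Q_m$ on a $K$-vector space of dimension at least $N_m$ have a common zero over a quadratic tower over $K$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being clear.
After passing to a quadratic tower, we have a common zero $x$ of $Q_1,\ldots,Q_{m-1}$.
Let $B_i$ be the polar bilinear form of $Q_i$. The subspace
$$\{y \mid B_1(x,y)=\cdots=B_{m-1}(x,y)=0\}$$
contains $x$ and has dimension at least $N_m-(m-1)=N_{m-1}+1$.
We apply the induction hypothesis to a complement of $x$ in this subspace.
Over a further quadratic tower we obtain a vector $y$, independent of $x$, such that $Q_1,\ldots,Q_{m-1}$ vanish on the span of $x$ and $y$.
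On this plane $Q_m$ has a zero over an extension of degree at most 2.
\end{proof}

Koll\'ar \cite[Theorems 1 and 2]{Ko} proved the following proposition. We will use it only in Sections \ref{s5} and \ref{s6}.

\begin{prop}\label{Kollar}
Let $X$ be a cubic hypersurface of dimension at least $2$ over a field $K$, and assume that $X(K)\neq\emptyset$. Then $X$ is unirational over $K$ in each of the following cases.
\begin{itemize}
\item[$({\rm i})$] $X$ is smooth.
\item[$({\rm ii})$] $K$ is perfect, and over the algebraic closure of $K$ the hypersurface $X$ is integral and is not a cone.
\end{itemize}
\end{prop}

\section{Additive subspaces}\label{s3}

Let $L$ be an extension of $K$. We say that a subspace $W$ of $V_L$ is additive if it has a basis $w_1,\ldots,w_m$ such that
\begin{equation}\label{additive}
F(t_1w_1+\cdots+t_mw_m)=F(w_1)t_1^3+\cdots+F(w_m)t_m^3
\end{equation}
as polynomials in $t_1,\ldots,t_m$.
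Since the characteristic is 3, this means that all partial derivatives of $F|_W$ vanish. Thus (\ref{additive}) then holds for every basis of $W$.
Every subspace of dimension one is additive.

\begin{lemma}\label{step}
Let $W\subset V$ be an additive subspace of dimension $m$, and assume $n\geq(m+1)^2$.
Then there is a quadratic tower $L$ over $K$ such that $W_L$ is contained in an additive subspace of $V_L$ of dimension $m+1$.
\end{lemma}
\begin{proof}
Take a basis $w_1,\ldots,w_m$ of $W$ and a complement $V'$ of $W$ in $V$.
The map $y\mapsto P(\,\cdot\,,y)|_W$ is a linear map from $V'$ to the space of quadratic forms on $W$.
Let $V''$ be its kernel. We have
$$\dim V''\geq (m+1)^2-m-\frac{m(m+1)}{2}=\frac{m(m+1)}{2}+1 .$$
By Lemma \ref{quadrics}, the $m$ quadratic forms $y\mapsto P(y,w_i)$ have a common zero $y\in V''_L$ for some quadratic tower $L$ over $K$.
Both $P(w,y)$ and $P(y,w)$ then vanish as polynomials in $w\in W_L$. Hence (\ref{polar}) gives
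$$F(w+ty)=F(w)+F(y)t^3 .$$
Since $y\notin W_L$, the subspace $W_L\oplus Ly$ is additive of dimension $m+1$.
\end{proof}

Starting from any subspace of dimension one and applying Lemma \ref{step} repeatedly, we obtain the following.

\begin{prop}\label{subspace}
If $n\geq m^2$, then $V_L$ contains an additive subspace of dimension $m$ for some quadratic tower $L$ over $K$.
\end{prop}

\section{Construction of rational points}\label{s4}

We keep the notation of Section \ref{s2}.

\begin{lemma}\label{insep}
If $n\geq4$, then $F$ has a zero over $K^{1/3}$.
\end{lemma}
\begin{proof}
By Proposition \ref{subspace}, there are a quadratic tower $L$ over $K$ and a plane in $V_L$ on which $F$ is given by
$$a_1t_1^3+a_2t_2^3=(a_1^{1/3}t_1+a_2^{1/3}t_2)^3 \qquad (a_1,a_2\in L).$$
So $F$ has a zero over $L^{1/3}$. This field is a quadratic tower over $K^{1/3}$, and we apply Lemma \ref{chord} over $K^{1/3}$.
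\end{proof}

For completeness we include the classical case of at most three variables (cf. Coray \cite{C}).

\begin{lemma}\label{curves}
Assume that $K$ is perfect and $n\leq3$. If $F$ has a zero over a finite extension $K'$ of $K$ of degree prime to $3$, then $F$ has a zero over $K$.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial. Let $n=2$ or $3$, and suppose that $F$ has no zero over $K$.
Then $F$ has no linear factor, and so it is irreducible over $K$.
If $n=2$, it follows that $3$ divides $[K':K]$, a contradiction.

Let $n=3$, and let $C$ be the plane cubic defined by $F$. It is geometrically reduced because $K$ is perfect.
Suppose that $C$ is geometrically reducible. Then it consists of three conjugate lines, each defined over a cubic extension of $K$.
They remain conjugate over $K'$, so a $K'$-point of $C$ lies on all of them.
Their unique common point is then rational over $K$, a contradiction.

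Thus $C$ is geometrically integral. If it is singular, its unique singular point is rational over $K$.
If it is smooth, it carries a divisor of degree 3 and one of degree prime to 3, hence one of degree 1. By the Riemann--Roch theorem this divisor is linearly equivalent to a rational point.
In both cases we have a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $K$ be a field of characteristic $3$, and let $F$ be a cubic form in $n$ variables over $K$.
\begin{itemize}
\item[$({\rm i})$] If $K$ is perfect and $n\geq4$, then $F$ has a zero over $K$.
\item[$({\rm ii})$] More generally, if $q=[K:K^3]$ is finite and $n\geq(q+1)^2$, then $F$ has a zero over $K$.
\end{itemize}
\end{theorem}
\begin{proof}
The assertion (i) is the case $q=1$ of (ii), so we prove (ii).
By Proposition \ref{subspace}, there are a quadratic tower $L$ over $K$ and an additive subspace of $V_L$ with a basis $w_1,\ldots,w_{q+1}$.
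By (\ref{degree}) the $q+1$ elements $F(w_i)$ of $L$ are linearly dependent over $L^3$.
That is, there are $c_1,\ldots,c_{q+1}\in L$, not all zero, such that
$$F(w_1)c_1^3+\cdots+F(w_{q+1})c_{q+1}^3=0 .$$
By (\ref{additive}) the vector $\sum c_iw_i$ is a zero of $F$ over $L$. Lemma \ref{chord} now gives a zero over $K$.
\end{proof}

Theorem \ref{main} (i) and Lemma \ref{curves} together cover all values of $n$.

\begin{corollary}\label{CSD}
Let $K$ be a perfect field of characteristic $3$. If a cubic hypersurface over $K$, of any dimension and with any singularities, has a point over a finite extension of degree prime to $3$, then it has a point over $K$.
\end{corollary}

\begin{remark}
The norm form $N$ of ${\bf F}_{27}/{\bf F}_3$ shows that the bound in (i) is best possible.
In (ii) the bound must grow with $q$. Indeed, let $K={\bf F}_3((u_1))\cdots((u_r))$, so that $q=3^r$, and consider the form in $3q$ variables
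$$\sum_{\alpha\in\{0,1,2\}^r}u_1^{\alpha_1}\cdots u_r^{\alpha_r}N(x_\alpha).$$
The valuations of its nonzero terms are distinct in ${\bf Z}^r/3{\bf Z}^r$, so it has no zero.
We do not know whether $3q+1$ variables always suffice.
\end{remark}

\section{Cubic fibrations}\label{s5}

A variety $Z$ over a field $k$ is called unirational if $k(Z)$ embeds over $k$ in a rational function field. We do not require the embedding to be separable.
A family of cubic hypersurfaces over a base of dimension at least 2 need not have a rational section.
In characteristic 3, however, Lemma \ref{insep} provides a section after Frobenius base change as soon as the fibers have dimension at least 2, and this base change preserves the rationality of the base.

\begin{theorem}\label{fibration}
Let $k$ be a perfect field of characteristic $3$, and let $f:Z\to B$ be a dominant morphism of varieties over $k$.
Assume that the generic fiber $X$ of $f$ is a cubic hypersurface of dimension at least $2$ in a projective space over $k(B)$, which is geometrically integral and geometrically not a cone.
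If $B$ is unirational, then so is $Z$.
\end{theorem}
\begin{proof}
Embed $k(B)$ in $K=k(u_1,\ldots,u_r)$.
By Theorem \ref{main} (i) and Proposition \ref{Kollar} (ii), there is a dominant rational map from a projective space to $X$ defined over $K^{\rm perf}$.
It involves only finitely many coefficients, so it is defined over
$$K'=K^{1/3^e}=k(u_1^{1/3^e},\ldots,u_r^{1/3^e})$$
for some $e$. Thus we have inclusions
$$k(Z)\subset K'(X_{K'})\subset K'(s_1,\ldots,s_m)$$
with indeterminates $s_i$, and the last field is rational over $k$.
\end{proof}

For example, over an algebraically closed field of characteristic 3, a general hypersurface of bidegree $(d,3)$ in ${\bf P}^r\times{\bf P}^m$ is unirational for all $d$, all $r$ and all $m\geq3$.

\section{Twisted forms}\label{s6}

In this section $K$ need not be perfect.
The equations we consider come from a perfect subfield of $K$, and this allows us to carry a solution over a purely inseparable extension back to $K$ by the Frobenius map.

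We begin with the Hermite--Joubert problem. Let $\sigma_j$ be the $j$-th elementary symmetric polynomial in $x_1,\ldots,x_n$.

\begin{lemma}\label{symmetric}
Let $n\geq5$. Over an algebraically closed field of characteristic $3$, the equation $\sigma_3=0$ defines in the hyperplane $\sigma_1=0$ of ${\bf P}^{n-1}$ an integral cubic hypersurface $X_n$ of dimension $n-3$, which is not a cone.
\end{lemma}
\begin{proof}
We have $\partial\sigma_3/\partial x_i=\sigma_2-x_i\sigma_1+x_i^2$.
Hence for $x$ and $y$ in the hyperplane $H$ defined by $\sigma_1=0$, the polar of $\sigma_3$ is
$$P(x,y)=\sum_{i=1}^n y_ix_i^2 .$$
This is not identically zero on $H\times H$, so $X_n$ is a hypersurface.
At a singular point $x$ of $X_n$ we have $P(x,y)=0$ for all $y\in H$, that is, $x_1^2=\cdots=x_n^2$.
So there are only finitely many singular points, and all their coordinates are nonzero.
A hypersurface of dimension at least 2 with finitely many singular points is integral.

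Suppose that $X_n$ is a cone with a vertex $v$. Then $v$ is a singular point, and the quadratic form $\sum v_ix_i^2$ vanishes on $H$.
But this form has rank $n\geq5$, while a quadratic form vanishing on a hyperplane has rank at most 2. This is a contradiction.
\end{proof}

\begin{theorem}\label{HJ}
Let $K$ be an infinite field of characteristic $3$, and let $E$ be an \'etale $K$-algebra of degree $n\geq5$.
Then $E$ is generated by an element whose characteristic polynomial has the form {\rm (\ref{HJform})}.
\end{theorem}
\begin{proof}
Put $E'=E\otimes_K K^{\rm perf}$. For $x\in E'$ we denote by $x_1,\ldots,x_n$ its images under the $n$ homomorphisms of $K^{\rm perf}$-algebras from $E'$ to an algebraic closure of $K$.
The functions $\sigma_j(x_1,\ldots,x_n)$ are, up to sign, the coefficients of the characteristic polynomial of $x$, and they are forms on $E'$ defined over $K^{\rm perf}$.
Let $X$ be the projective variety over $K^{\rm perf}$ given by $\sigma_1=\sigma_3=0$.
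It is a cubic hypersurface in a hyperplane, and in the coordinates $x_1,\ldots,x_n$ it becomes $X_n$.

By Theorem \ref{main} (i), $X$ has a rational point. By Lemma \ref{symmetric} and Proposition \ref{Kollar} (ii), it is unirational.
Since $K^{\rm perf}$ is infinite, its rational points are Zariski dense.
As $X_n$ is an integral cubic hypersurface in ${\bf P}(H)$, it lies in none of the hyperplanes $x_i=x_j$.
Therefore there is an element $x\in E'$ with $\sigma_1=\sigma_3=0$ such that $x_1,\ldots,x_n$ are distinct.

For $e$ sufficiently large, $y=x^{3^e}$ belongs to $E$.
Its images $y_i=x_i^{3^e}$ are again distinct, so $y$ generates $E$ over $K$.
Finally $\sigma_j(y_1,\ldots,y_n)=\sigma_j(x_1,\ldots,x_n)^{3^e}$ vanishes for $j=1,3$.
\end{proof}

Next let $k$ be a perfect field of characteristic 3, let $\rho:G\to\GL_n(k)$ be a representation of a finite group, and let $F$ be a $G$-invariant cubic form on $k^n$.
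Let $K$ be any extension of $k$, and let $M$ be a Galois algebra over $K$ with group $G$.
We let $G$ act on $M^n$ by
$$g\cdot(x_1,\ldots,x_n)=\rho(g)(gx_1,\ldots,gx_n).$$
By Galois descent $(M^n)^G$ is a $K$-vector space of dimension $n$, and $F$ induces on it a cubic form $F_M$ over $K$.
We call $F_M$ the twist of $F$ by $M$. It becomes equivalent to $F$ over a separable closure of $K$.

\begin{theorem}\label{twist}
With this notation, assume $n\geq4$.
\begin{itemize}
\item[$({\rm i})$] The form $F_M$ has a zero over $K$.
\item[$({\rm ii})$] If the hypersurface $F=0$ is smooth, then the hypersurface $F_M=0$ is unirational over $K$.
\end{itemize}
\end{theorem}
\begin{proof}
Replacing the entries of $\rho$ and the coefficients of $F$ by their cube roots, we get a representation $\rho'$ over $k$ and a cubic form $F'$ invariant under $\rho'$.
Put $M'=M\otimes_K K^{1/3}$.
We apply Lemma \ref{insep} to the twist of $F'$ by $M$, and obtain a nonzero vector $x\in M'^{\,n}$ such that
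$$F'(x)=0,\qquad \rho'(g)(gx_1,\ldots,gx_n)=x\quad(g\in G).$$
Put $y=(x_1^3,\ldots,x_n^3)$.
The cube of any element of $M'$ lies in $M$, so $y\in M^n$. Moreover $y\neq0$, because the \'etale algebra $M'$ is reduced.
Cubing the equations above, we see that $F(y)=0$ and $\rho(g)(gy_1,\ldots,gy_n)=y$ for all $g\in G$.
This proves (i). The assertion (ii) follows from (i) and Proposition \ref{Kollar} (i).
\end{proof}

\begin{remark}
In the language of Duncan--Reichstein \cite{DR}, the assertion (ii) says that the action of $G$ on the smooth hypersurface $F=0$ is very versal.
Thus if this action is faithful, the essential dimension of $G$ over $k$ is at most $n-2$.
For instance, Klein's cubic threefold
$$x_1^2x_2+x_2^2x_3+x_3^2x_4+x_4^2x_5+x_5^2x_1=0$$
and its linear action of $\PSL_2({\bf F}_{11})$ have good reduction in characteristic 3 (cf. Adler \cite{A}).
Hence $\ed_k(\PSL_2({\bf F}_{11}))\leq3$ if $k$ is algebraically closed of characteristic 3.
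Over ${\bf C}$ the same inequality is derived in \cite{DR} assuming the conjecture of Cassels and Swinnerton-Dyer.
\end{remark}

\section{Quartic forms in characteristic 2}\label{s7}

In this section $K$ is a perfect field of characteristic 2.
Lemma \ref{chord} has no analogue for quartic forms, so we must avoid extending the ground field.
Following Birch \cite{Bi}, we choose the two vectors spanning our line in such an order that no cubic equation has to be solved.
We first recall a standard fact.

\begin{lemma}\label{conic}
A quadratic form $Q$ in at least three variables over $K$ has a zero.
\end{lemma}
\begin{proof}
The polar form of $Q$ is alternating, so there are two independent vectors which are orthogonal to each other.
On their span $Q$ is given by $as^2+bt^2=(a^{1/2}s+b^{1/2}t)^2$.
\end{proof}

\begin{theorem}\label{quartic}
Every quartic form in at least $25$ variables over a perfect field of characteristic $2$ has a zero.
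\end{theorem}
\begin{proof}
Let $F$ be a quartic form on a vector space $V$ of dimension at least 25. We write
$$F(x+ty)=F(x)+F_{3,1}(x,y)t+F_{2,2}(x,y)t^2+F_{1,3}(x,y)t^3+F(y)t^4,$$
where $F_{i,j}$ has degree $i$ in $x$ and degree $j$ in $y$.
Choose a decomposition $V=U\oplus U'$ with $\dim U=4$.
The map $y\mapsto F_{3,1}(\,\cdot\,,y)|_U$ is a linear map from $U'$ to the space of cubic forms on $U$, which has dimension 20.
Since $\dim U'\geq21$, its kernel contains a vector $y\neq0$.

We fix this $y$. The equation $F_{1,3}(x,y)=0$ defines a subspace of $U$ of dimension at least 3.
By Lemma \ref{conic}, this subspace contains a vector $x\neq0$ with $F_{2,2}(x,y)=0$.
The vectors $x$ and $y$ are independent, and
$$F(sx+ty)=F(x)s^4+F(y)t^4=\bigl(F(x)^{1/4}s+F(y)^{1/4}t\bigr)^4 .$$
Hence $F$ has a zero in their span.
\end{proof}

We close with a question suggested by Theorems \ref{main} and \ref{quartic}.

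\medskip
\noindent
{\bf Question.} {\it Let $d$ be a power of a prime $p$. Does every form of degree $d$ in sufficiently many variables over a perfect field of characteristic $p$ have a zero?}

\medskip
\noindent
The answer is affirmative for $d\leq4$ by the results above. For $d=5$ the same procedure leaves the terms of bidegrees $(2,3)$ and $(3,2)$, and we do not know how to remove them.

\begin{thebibliography}{99}
\bibitem{A} A.\ Adler, On the automorphism group of a certain hypersurface, J. Algebra, 52 (1978), 146--165.
\bibitem{Bi} B.\ J.\ Birch, Homogeneous forms of odd degree in a large number of variables, Mathematika, 4 (1957), 102--105.
\bibitem{BR} M.\ Brassil and Z.\ Reichstein, The Hermite--Joubert problem over $p$-closed fields, in ``Algebraic Groups: Structure and Actions'', Proc. Sympos. Pure Math. 94, Amer. Math. Soc., 2017.
\bibitem{Br} R.\ Brauer, A note on systems of homogeneous algebraic equations, Bull. Amer. Math. Soc., 51 (1945), 749--755.
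\bibitem{CM} J.-L.\ Colliot-Th\'el\`ene and D.\ Madore, Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un, J. Inst. Math. Jussieu, 3 (2004), 1--16.
\bibitem{C} D.\ F.\ Coray, Algebraic points on cubic hypersurfaces, Acta Arith., 30 (1976), 267--296.
\bibitem{DR} A.\ Duncan and Z.\ Reichstein, Versality of algebraic group actions and rational points on twisted varieties, J. Algebraic Geom., 24 (2015), 499--530.
\bibitem{KK} K.\ Kato and T.\ Kuzumaki, The dimension of fields and algebraic $K$-theory, J. Number Theory, 24 (1986), 229--244.
\bibitem{Ko} J.\ Koll\'ar, Unirationality of cubic hypersurfaces, J. Inst. Math. Jussieu, 1 (2002), 467--476.
\bibitem{Le} D.\ B.\ Leep, Systems of quadratic forms, J. Reine Angew. Math., 350 (1984), 109--116.
\bibitem{Lw} D.\ J.\ Lewis, Cubic forms over algebraic number fields, Mathematika, 4 (1957), 97--101.
\bibitem{R} Z.\ Reichstein, On a theorem of Hermite and Joubert, Canad. J. Math., 51 (1999), 69--95.
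\bibitem{V} C.\ Voisin, Rank 2 vector bundles and degrees of points of del Pezzo surfaces, preprint, 2025.
\end{thebibliography}
\end{document}
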